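\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{qstn}{Question}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\tr}{tr}

\title[A power saving for quadratic polynomials]{A power saving for rational preperiodic points of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
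We prove that a quadratic polynomial over a number field $K$ with $s$ primes of bad reduction has $O((s+1)^{1-\eta})$ preperiodic points in $K$, where $\eta>0$ is absolute and the implied constant depends only on $[K:\QQ]$. The result is unconditional, makes no assumption on the height of the polynomial, and improves Benedetto's bound $O(s\log s)$ by a power of $s$. The main tool is a zero estimate which shows that sufficiently many approximate relations among preperiodic points force exact ones.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $\phi:\PP^1\to\PP^1$ be an endomorphism of degree at least $2$ defined over $K$. A point is \emph{preperiodic} for $\phi$ when its forward orbit is finite, and we write $\PrePer(\phi,K)$ for the set of such points in $\PP^1(K)$. Northcott~\cite{Northcott} showed that this set is finite. The Uniform Boundedness Conjecture of Morton and Silverman~\cite{MS} predicts that its size is bounded in terms of $\deg\phi$ and $[K:\QQ]$.

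In degree $2$, most work has concerned maps with a rational periodic critical point. If this point is fixed, the map is conjugate to a quadratic polynomial. Poonen~\cite{Poonen} listed the possible preperiodicity graphs of these polynomials over $\QQ$, assuming the conjecture of Flynn, Poonen and Schaefer~\cite{FPS} that rational cycles have length at most $3$. Canci and Vishkautsan~\cite{CV} gave the analogous list for a critical point of period $2$, and Vishkautsan~\cite{V} for period $3$, again assuming that long cycles do not occur.

Looper~\cite{Looper1,Looper2} deduced uniform boundedness for polynomials from a generalization of the $abc$ conjecture. Zhang~\cite{Zhang} recently proved it unconditionally, over each number field, for $z^d+c$ with $d\ge4$. His proof uses Kummer theory of exponent $d-1$, which gives nothing when $d=2$. For quadratic polynomials the general unconditional bounds depend on the number $s$ of primes of bad reduction. Call and Goldstine~\cite{CG} obtained $2^{s+2}+1$ over $\QQ$, and Benedetto~\cite{Ben} reduced this to $O(s\log s)$; see \cite[\S1]{Zhang} for later bounds of the same kind. We lower the exponent of $s$.

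\begin{thm}\label{thm:main}
There is an absolute constant $\eta>0$ with the following property. Let $K$ be a number field of degree at most $D$, and let $\phi\in K[z]$ be a quadratic polynomial with potentially good reduction at all but $s$ finite places of $K$. Then
\[
\#\PrePer(\phi,K)\le C(D)\,(s+1)^{1-\eta},
\]
where $C(D)$ depends only on $D$.
\end{thm}

Since $z^2+c$ has good reduction wherever $c$ is integral, we get the following.

\begin{cor}
There is an absolute constant $c_0>0$ such that, if $c\in\QQ$ and $z^2+c$ has a rational point of period $n$, then the denominator of $c$ has at least $c_0n^{1+\eta}-1$ distinct prime factors.
\end{cor}

Theorem~\ref{thm:main} falls short of uniform boundedness, and the value of $\eta$ given by the proof is extremely small. It does pass a natural barrier. Benedetto's argument works over every global field, and in that generality no bound in terms of $s$ alone can be sublinear. Indeed, in characteristic $2$ the polynomial $z^2+\lambda z$ defines the Carlitz module. The torsion points of a prime of degree $n$ give $2^n$ preperiodic points over a function field in which $\lambda$ has at most $2^n-1$ poles.

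We prove Theorem~\ref{thm:main} in three steps. At a bad place the $N$ rational preperiodic points lie in two small discs, so the place determines a vector in $\{0,1\}^N$. This vector labels a cusp of the dynamical modular curve, where the points have power series expansions with integer coefficients. Suppose that $N\ge s^{1-\eta}$. In Section~\ref{sec:itin} we select a set of these cusps on which every function is a polynomial of degree $O(\eta\log s)$. In Section~\ref{sec:rel} we use the product formula to show that far more polynomials vanish to high order at these cusps than a dimension count predicts. This step is in the spirit of Runge's method (see Bombieri~\cite{Bom}, and Bilu and Parent~\cite{BP} for classical modular curves). The bad primes may be about as small as $s$, so the order of vanishing we obtain is only a small multiple of $\log s$. In Section~\ref{sec:zero} we prove a zero estimate that works at this low order (Theorem~\ref{thm:zero}). It turns the approximate relations into exact ones, and these contradict the Galois theory of generic preperiodic points.

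The interpolation degree in the first step is of order $\log(s/N)$, and it has to be small compared with $\log s$. This is what limits $\eta$.

\begin{qstn}
Does Theorem~\ref{thm:main} hold for every $\eta<1$? Is there a similar power saving for quadratic maps with a rational critical point of period $3$ or $4$?
\end{qstn}

\section{Background}

For a place $v$ of $K$, let $|\cdot|_v$ extend one of the usual absolute values of $\QQ$, and put $n_v=[K_v:\QQ_v]/[K:\QQ]$. The product formula reads $\sum_v n_v\log|x|_v=0$ for $x\in K^*$. The residue characteristic of a finite place $v$ is denoted by $p_v$.

After adjoining a finite fixed point to $K$, we may conjugate a quadratic polynomial to the normal form
\begin{equation}\label{eq:normal}
\phi(z)=z(\lambda-z).
\end{equation}
Here $\lambda$ is the multiplier of the fixed point, so it is integral at every place of potentially good reduction. The extension at most doubles $D$ and $s$. It is therefore enough to prove Theorem~\ref{thm:main} for \eqref{eq:normal}, with $s$ now denoting the number of finite places at which $|\lambda|_v>1$. We write $\cP$ for the set of preperiodic points of $\phi$ in $K$, and $N=\#\cP$.

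We use two known results. The first is Benedetto's bound \cite[Theorem 7.1]{Ben}:
\begin{equation}\label{eq:ben}
N\ll_D (s+2)\log(s+2).
\end{equation}
The second is due to Doyle \cite[Theorems 1.8 and 5.2]{Doyle}, building on work of Bousch and Morton. For $c$ transcendental, the Galois group over $\CC(c)$ of the field generated by all preperiodic points of $z^2+c$ consists of all permutations of these points that commute with the map.

The substitution $z\mapsto\lambda/2-z$ conjugates \eqref{eq:normal} to $z^2+c$ with $c=\lambda/2-\lambda^2/4$, and $\lambda/2$ is a fixed point of the latter. So for transcendental $\lambda$, the Galois group over $\CC(\lambda)$ contains every permutation that commutes with $\phi$ and fixes its two finite fixed points.

\begin{lem}\label{lem:galois}
Let $\lambda$ be transcendental over $\CC$, and let $X\subset\overline{\CC(\lambda)}$ be a set of $N$ preperiodic points of \eqref{eq:normal} with $\phi(X)\subseteq X$. The products of at most three elements of $X$ span a $\CC(\lambda)$-vector space of dimension $\gg N^{3/2}$.
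\end{lem}

\begin{proof}
We may assume that $N$ is large. Suppose first that some $x\in X$ has period $n\ge\sqrt N$. All points of period $n$ are conjugate, so $x$ has degree at least $2^{n-1}$ over $\CC(\lambda)$. The products $\phi^i(x)\phi^j(x)\phi^k(x)$ with $0\le i<j<k\le n-2$ are polynomials in $x$ of distinct degrees below $2^{n-1}$. Hence they are linearly independent.

Now suppose that all cycles in $X$ are shorter than $\sqrt N$. Add to $X$ the points $0,\lambda,1,\lambda-1$ and the points $\lambda-x$ for $x\in X$. This does not change the span in question. The enlarged set is built from $\{0,\lambda,1,\lambda-1\}$ by steps of two kinds: adding a cycle of length at least $2$ together with its preimages, and adding the two preimages of a non-periodic point already present. The number of steps is $r\ge (N-4)/(2\sqrt N)$.

At step $i$ there is a Galois automorphism that fixes all earlier points and moves a new point $x_i$. In the first case it rotates the component of the new cycle, and in the second it exchanges the trees of preimages of the two new points. Thus $x_i\notin\CC(\lambda,x_1,\dots,x_{i-1})$, and the $\binom r3$ products $x_ix_jx_k$ with $i<j<k$ are linearly independent.
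\end{proof}

\section{Itineraries at the bad places}\label{sec:itin}

In this section and the next we fix $0<\eta\le1/10$ and assume that
\begin{equation}\label{eq:assume}
N\ge s^{1-\eta},\qquad s\text{ is sufficiently large in terms of $D$ and $\eta$.}
\end{equation}
Implied constants in these two sections may depend on $D$.

Let $\Sigma$ consist of the $s$ finite places with $|\lambda|_v>1$ and the archimedean places with $|\lambda|_v\ge16$. Put
\[
h=\sum_{v\in\Sigma}n_v\log|\lambda|_v,\qquad \mu_v=\frac{n_v\log|\lambda|_v}{h}\quad(v\in\Sigma).
\]
Then $\mu$ is a probability measure on $\Sigma$, and $h\ge (s\log2)/D$.

A point $a\in\cP$ has bounded orbit. Therefore $|a|_v\le\max(1,|\lambda|_v)$ if $v$ is finite, and $|a|_v\le1+|\lambda|_v$ if $v$ is archimedean. The numbers $y_a=a/\lambda$ satisfy
\begin{equation}\label{eq:logistic}
y_a-y_a^2=\lambda^{-1}y_{\phi(a)}.
\end{equation}
So for $v\in\Sigma$ there is a unique $b_v(a)\in\{0,1\}$ such that $|y_a-b_v(a)|_v$ is less than $1$ (for finite $v$) or less than $1/4$ (for archimedean $v$). This defines a vector $b_v\in\{0,1\}^{\cP}$. The \emph{itinerary} of $a$ at $v$ is the sequence $(b_v(\phi^i(a)))_{i\ge0}$.

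From \eqref{eq:logistic} we get $(y_a-y_{a'})(1-y_a-y_{a'})=\lambda^{-1}(y_{\phi(a)}-y_{\phi(a')})$. If $b_v(a)=b_v(a')$, the second factor on the left has absolute value $1$ for finite $v$, and at least $1/2$ otherwise. So if the itineraries of $a$ and $a'$ at $v$ agree in their first $m$ terms, then
\begin{equation}\label{eq:close}
|a-a'|_v\le
\begin{cases}|\lambda|_v^{1-m}&\text{if $v$ is finite},\\ 2^{m+2}|\lambda|_v^{1-m}&\text{if $v$ is archimedean}.\end{cases}
\end{equation}
In particular, distinct points have distinct itineraries.

Define the \emph{correlation} of $b,b'\in\{0,1\}^{\cP}$ by
\[
\gamma(b,b')=\frac1N\sum_{a\in\cP}(1-2b(a))(1-2b'(a)).
\]
As in \cite{Ben} and \cite{Looper1}, our first estimate comes from applying the product formula to differences of preperiodic points.

\begin{lem}\label{lem:corr}
We have $\displaystyle\sum_{v,v'\in\Sigma}\mu_v\mu_{v'}\gamma(b_v,b_{v'})^2\ll\frac{(\log s)^3}{N}$.
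\end{lem}

\begin{proof}
Put $L=\lceil\log_2N\rceil$. By \eqref{eq:ben}, both $L$ and $N/h$ are $O(\log s)$. Let $E_{v,m}$ be the matrix indexed by $\cP$ whose $(a,a')$ entry is $1$ if the itineraries of $a$ and $a'$ at $v$ agree in their first $m$ terms, and $0$ otherwise. Let $J$ be the all-ones matrix, and put
\[
B=\sum_{v\in\Sigma}\mu_v\sum_{m=1}^L\bigl(E_{v,m}-2^{-m}J\bigr).
\]
Since $E_{v,m}$ describes a partition into at most $2^m$ classes, each summand is positive semidefinite by the Cauchy--Schwarz inequality.

For $a\ne a'$, apply the product formula to $a-a'$. Use \eqref{eq:close} on $\Sigma$, the bound $1$ at the other finite places, and the bound $34$ at the other archimedean places. This gives
\[
\sum_{v\in\Sigma}\mu_v\sum_{m=1}^LE_{v,m}(a,a')\le1+\frac{L+6}{h},\qquad\text{so}\qquad B(a,a')\le\frac1N+\frac{L+6}h .
\]
All entries of $B$ have absolute value at most $L$. The positive entries therefore have sum $O(N(\log s)^2)$. The sum of all entries is nonnegative, so the sum of their absolute values satisfies the same estimate. Hence $\tr(B^2)\ll N(\log s)^3$.

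Let $G$ be the part of $B$ with $m=1$. Both $G$ and $B-G$ are positive semidefinite, so $\tr(G^2)\le\tr(GB)\le\tr(B^2)$. Finally $G(a,a')=\frac12\sum_v\mu_v(1-2b_v(a))(1-2b_v(a'))$, so the sum in the statement equals $4\tr(G^2)/N^2$.
\end{proof}

We say that $T\subseteq\{0,1\}^{\cP}$ \emph{has interpolation in degree $k$} if every function $T\to\QQ$ is the restriction of a polynomial of degree at most $k$ with rational coefficients. The halving argument in the next proof is adapted from Wigderson and Yehudayoff~\cite{WY}.

\begin{lem}\label{lem:interp}
Let $\Lambda\ge2$, and suppose that $\sum_{b'\in T}\gamma(b,b')^2\le\Lambda$ for every $b\in T$. Then $T$ has interpolation in degree $20\log_2\Lambda$.
\end{lem}

\begin{proof}
By duality it is enough, given a nonzero $\alpha:T\to\QQ$, to find a polynomial $P$ of this degree with $\sum_b\alpha(b)P(b)\ne0$. Scale $\alpha$ so that $\max|\alpha|=|\alpha(b_0)|=1$. Put
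\[
q=\lfloor12\log_2\Lambda\rfloor+5,\quad \beta(b)=\alpha(b)\gamma(b_0,b)^q,\quad H=\{b\in T:|\gamma(b_0,b)|\ge1/\Lambda\}.
\]
Then $\#H\le m:=\Lambda^3$, and $\sum_{b\notin H}|\beta(b)|\le\Lambda^{3-q}$.

Consider pairs $(C,b)$, where $C$ is a subcube obtained by fixing $r$ coordinates, $b\in C\cap H$, and
\[
\#(C\cap H)\le2^{-r}m,\qquad|\beta(b)|\ge(2m)^{-r}.
\]
The whole cube and $b_0$ form such a pair with $r=0$, and always $r\le\log_2m$. Choose a pair with $r$ maximal. Suppose that another point $b'\in C\cap H$ had $|\beta(b')|\ge(2m)^{-r-1}$. Split $C$ along a coordinate in which $b$ and $b'$ differ. The half with fewer points of $H$ contains $b$ or $b'$, which contradicts the maximality of $r$. So there is no such $b'$, and
\[
\Bigl|\sum_{b'\in C\cap H}\beta(b')\Bigr|\ge\tfrac12(2m)^{-r}\ge\Lambda^{-12\log_2\Lambda-1}>\Lambda^{3-q}.
\]
Thus we may take for $P$ the product of $\gamma(b_0,\cdot)^q$ and the indicator function of $C$. Its degree is at most $q+r\le20\log_2\Lambda$.
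\end{proof}

\begin{prop}\label{prop:T}
There is a set $\Sigma_0\subseteq\Sigma$ of finite places such that:
\begin{enumerate}
\item $\mu(\Sigma_0)\ge1/2$;
\item $\max(p_v,|\lambda|_v)\ge s^{3/4}$ for every $v\in\Sigma_0$;
\item the set $T=\{b_v:v\in\Sigma_0\}$ has interpolation in degree $\lceil40\eta\log_2s\rceil$.
\end{enumerate}
\end{prop}

\begin{proof}
We discard four sets of places from $\Sigma$.
\begin{itemize}
\item The archimedean places. There are at most $D$ of them, and the diagonal terms in Lemma~\ref{lem:corr} show that each has measure $o(1)$.
\item The finite places with $\max(p_v,|\lambda|_v)<s^{3/4}$. Their measure is at most $s^{3/4}(\log s)/h=o(1)$.
\item The finite places with $\mu_v<1/(10s)$. Their measure is at most $1/10$.
\item The places with $\sum_{v'}\mu_{v'}\gamma(b_v,b_{v'})^2>s^{2\eta-1}/10$. By Lemma~\ref{lem:corr}, \eqref{eq:assume} and Markov's inequality, their measure is $O(s^{-\eta}(\log s)^3)=o(1)$.
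\end{itemize}
The remaining set $\Sigma_0$ satisfies (1) and (2). For $v\in\Sigma_0$ we have $\sum_{v'\in\Sigma_0}\gamma(b_v,b_{v'})^2\le s^{2\eta}$, so (3) follows from Lemma~\ref{lem:interp}.
\end{proof}

\section{Approximate relations}\label{sec:rel}

Introduce variables $\theta$ and $Y=(Y_a)_{a\in\cP}$, and put
\[
Q_a=Y_a-Y_a^2-\theta Y_{\phi(a)}\qquad(a\in\cP).
\]
At $\theta=0$ and $Y=b\in\{0,1\}^{\cP}$, the Jacobian matrix of these polynomials is diagonal with entries $\pm1$. By Hensel's lemma they have a unique common zero $y(b)\equiv b\pmod\theta$ over $\cO=\QQ[[\theta]]$, and its coordinates lie in $\ZZ[[\theta]]$. Let
\[
\pi_b:\cO[Y]\to\cO
\]
be evaluation at $y(b)$. For a finite place $v\in\Sigma$, equation \eqref{eq:logistic} and uniqueness in Hensel's lemma over $K_v$ give
\begin{equation}\label{eq:special}
P\bigl(\lambda^{-1},(y_a)_a\bigr)=\pi_{b_v}(P)\big|_{\theta=\lambda^{-1}}\quad\text{in }K_v,\qquad P\in\ZZ[\theta,Y].
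\end{equation}

The coordinates of $y(b)$ are holomorphic and bounded by $2$ on the complex disc $|\theta|<1/16$. To see this, iterate the substitution
\[
y_a\longmapsto b(a)+(1-2b(a))\,\frac{1-\sqrt{1-4\theta y_{\phi(a)}}}2,
\]
starting from $b$. It preserves this class of functions, and its iterates converge coefficientwise to $y(b)$.

For $T\subseteq\{0,1\}^{\cP}$ and positive integers $\ell,t$, define
\begin{equation}\label{eq:GR}
\begin{aligned}
\cG&=\{P\in\QQ[\theta,Y]:\deg_\theta P<\ell,\ \deg_YP\le\ell\},\\
\cR&=\{P\in\cG:\pi_b(P)\in\theta^t\cO\text{ for all }b\in T\},
\end{aligned}
\end{equation}
where $\deg_Y$ is the total degree. The subspace $\cR$ is defined by $t\cdot\#T$ linear conditions. We show that most of them are redundant when $T$ comes from the bad places.

\begin{prop}\label{prop:rank}
Let $T$ be as in Proposition~\ref{prop:T}, and put
\[
\tau=\#T,\qquad t=\lfloor(\log_2s)/80\rfloor,\qquad\ell=\lfloor t/1000\rfloor.
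\]
Then $\dim_\QQ\cG/\cR\le50\ell\tau$.
\end{prop}

\begin{proof}
If not, there are $R=50\ell\tau$ monomials $m_1,\dots,m_R\in\cG$ that are linearly independent modulo $\cR$. Note that $R\ll s\log s$. By the \emph{jet coefficients} of $P\in\cG$ we mean the coefficients of $\theta^j$ in $\pi_b(P)$, for $j<t$ and $b\in T$. By Cauchy's estimate, the jet coefficients of each $m_i$ are integers of absolute value at most $2^\ell16^t\le s^{1/16}$.

Choose integers $c_i$ with $|c_i|\le s^{1/8}$, uniformly and independently. By Hoeffding's inequality, a given jet coefficient of $\sum c_im_i$ exceeds
\[
X=s^{3/16}\sqrt R\,\log s
\]
in absolute value with probability at most $2\exp(-(\log s)^2/2)$. There are at most $s^2$ jet coefficients. So at least $\frac12s^{R/8}$ of these sums have all their jet coefficients bounded by $X$.

For large $s$ we have $2X+1<s^{3/4}$. The jet coefficients with $j<5\ell$ of these sums therefore take at most $s^{5\ell\tau}<\frac12s^{R/8}$ systems of values. Subtracting two sums with the same values, we get a nontrivial integer combination $P$ of the $m_i$ such that:
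\begin{itemize}
\item the coefficients of $P$ are at most $2s^{1/8}$ in absolute value;
\item $\pi_b(P)\in\theta^{5\ell}\ZZ[[\theta]]$ for every $b\in T$;
\item the jet coefficients of $P$ are less than $s^{3/4}$ in absolute value.
\end{itemize}

Put $x=\lambda^{2\ell}P(\lambda^{-1},(y_a)_a)\in K$. At finite places $|x|_v\le\max(1,|\lambda|_v)^{2\ell}$. At archimedean places the same holds with an extra factor $2^{\ell+1}Rs^{1/8}$. For $v\in\Sigma_0$, \eqref{eq:special} gives the better bound $|x|_v\le|\lambda|_v^{2\ell-5\ell}$. If $x\ne0$, then
\[
0=\sum_vn_v\log|x|_v\le2\ell h-5\ell h\,\mu(\Sigma_0)+O(\log s)\le-\tfrac12\ell h+O(\log s).
\]
This is impossible because $h\gg s$. Hence $x=0$.

Now let $v\in\Sigma_0$. By \eqref{eq:special}, the series $\pi_{b_v}(P)\in\ZZ[[\theta]]$ vanishes $v$-adically at $\lambda^{-1}$. If the series is nonzero, its first nonzero coefficient $c$ must satisfy $|c|_v\le|\lambda|_v^{-1}<1$. As $c$ is an integer, it follows that $|c|\ge\max(p_v,|\lambda|_v)\ge s^{3/4}$. So $c$ is not a jet coefficient, and $\pi_{b_v}(P)\in\theta^t\cO$. We conclude that $P\in\cR$, contrary to the choice of the $m_i$.
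\end{proof}

\section{A zero estimate}\label{sec:zero}

The next theorem is purely algebraic. In it $\cP$ may be any finite set with a self-map $\phi$. The polynomials $Q_a$, the maps $\pi_b$ and the spaces \eqref{eq:GR} are defined as before. The essential point is that the constants do not depend on the number of variables.

\begin{thm}\label{thm:zero}
There is an absolute constant $M\ge3$ with the following property. Let $T\subseteq\{0,1\}^{\cP}$ be a set of size $\tau\ge1$ with interpolation in degree $k_0\ge1$. Suppose that
\[
\ell\ge Mk_0,\qquad t\ge1000\ell,\qquad\dim_\QQ\cG/\cR\le50\ell\tau.
\]
Then there is $b\in T$ such that $\pi_b(P)=0$ for every $P\in\cR$ with $\deg_YP\le3$.
\end{thm}

Let $V_k\subset\cO[Y]$ be the module of polynomials of degree at most $k$. For $k\le\ell$, let $I_k$ be the $\cO$-span of $\cR\cap V_k$. Then $V_jI_k\subseteq I_{j+k}$ for $j+k\le\ell$, we have $\pi_b(I_k)\subseteq\theta^t\cO$ for $b\in T$, and $Q_a\in I_2$. By interpolation and Nakayama's lemma, the map $(\pi_b)_b:V_{k_0}\to\cO^T$ is surjective. For $b\in T$ we fix $\varepsilon_b\in V_{k_0}$ with $\pi_b(\varepsilon_b)=1$ and $\pi_{b'}(\varepsilon_b)=0$ for all other $b'\in T$. We write $\ord$ for the $\theta$-adic valuation.

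\begin{lem}\label{lem:size}
For $j\le k\le\ell$, each of the modules $V_k/I_k$ and $V_k/(V_j+I_k)$ has rank at most $50\tau$, and its torsion submodule has length at most $50\ell\tau$.
\end{lem}

\begin{proof}
Each has the form $C=(U\otimes\cO)/\cO R$. Here $U$ is a finite-dimensional $\QQ$-vector space, and $R$ is a subspace of codimension $r\le50\ell\tau$ in the space $U[\theta]_{<\ell}$ of polynomials of degree less than $\ell$. If $u_1,\dots,u_n\in U$ are $\cO$-independent in $C$, then the elements $\theta^iu_j$ with $i<\ell$ are $\QQ$-independent modulo $R$. So the rank is at most $r/\ell$.

The module $C$ is the quotient of $(U[\theta]_{<\ell}/R)\otimes_\QQ\cO$ by the elements $x\otimes\theta-\theta x\otimes1$ with $x\in U[\theta]_{<\ell-1}$. It is therefore the cokernel of a matrix with $r$ rows whose entries are polynomials of degree at most $1$ in $\theta$. The length of its torsion is at most the order of a nonzero minor of maximal size, which is at most $r$.
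\end{proof}

We will use generic linear combinations. Given $u_1,\dots,u_r\in\cO[Y]$, take indeterminates $\xi=(\xi_1,\dots,\xi_r)$, and call $u=\sum\xi_iu_i$ the \emph{generic element} of the module $Z=\sum\cO u_i$. Let $\cO'$ be the localization of $\cO[\xi]$ at the prime $(\theta)$. It is a discrete valuation ring with uniformizer $\theta$. We write $X'=X\otimes_\cO\cO'$; this operation is exact and preserves ranks and lengths. The maps $\pi_b$ extend $\cO'$-linearly.

For $k\ge k_0$ and an $\cO'$-submodule $W\subseteq V_k'$, put
\[
\ord_bW=\min\Bigl(t,\ \min_{w\in W}\ord\pi_b(w)\Bigr).
\]
Since $V'_k\to(\cO')^T$ is surjective, we have
\begin{equation}\label{eq:average}
\sum_{b\in T}\ord_bW\le\len\bigl(V_k'/(W+\theta^tV_k')\bigr).
\end{equation}

The next lemma turns a multiplier for the generic element into a single multiplier for all elements. It is a variant of the classical argument on contents of products of polynomials; compare also Flanders~\cite{Flanders} on spaces of matrices of bounded rank.

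\begin{lem}\label{lem:generic}
Let $u$ be the generic element of $Z$, and let $X\subseteq\cO[Y]$ be an $\cO$-submodule. Suppose that $w\in V_k'$ satisfies $u^nw\in X'$ and $\pi_b(w)\ne0$. Then there is $w_0\in V_k$ with
\[
\ord\pi_b(w_0)=\ord\pi_b(w),\qquad w_0^{n+1}Z^n\subseteq V_{nk}X.
\]
\end{lem}

\begin{proof}
After multiplying by a unit of $\cO'$ we may assume that $w\in V_k[\xi]$ and $u^nw\in X[\xi]$. Choose $\xi_0\in\QQ^r$ at which the lowest $\theta$-coefficient of $\pi_b(w)$ does not vanish, and put $w_0=w(\xi_0)$.

For $c\in\QQ^r$, substitute $\xi=\xi_0+\sigma c$, and write $u^n=\sum A_i\sigma^i$ and $w=\sum w_i\sigma^i$. The coefficients $x_i=\sum_{j\le i}A_jw_{i-j}$ of the product lie in $X$, and
\[
w_0^{i+1}A_i=w_0^ix_i-\sum_{j<i}(w_0^{j+1}A_j)\,w_0^{i-j-1}w_{i-j}.
\]
By induction $w_0^{i+1}A_i\in V_{ik}X$. Now $A_n=(\sum c_iu_i)^n$, and in characteristic $0$ these powers span $Z^n$ as $c$ varies.
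\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
We write $P\equiv P'$ if $P-P'\in I_k$ with $k$ at most an absolute constant times $k_0$. We will take $\cO$-linear combinations of such congruences, and multiply them a bounded number of times by polynomials of degree $O(k_0)$. The constant $M$ is chosen so that all indices and degrees of size $O(k_0)$ below are at most $(M-1)k_0$, hence at most $\ell-k_0$.

\smallskip\noindent\textbf{Step 1: torsion.}
Let $\kappa_b$ be the minimum of $t$ and the numbers $\ord\pi_b(x)$, where $x\in V_{\ell-k_0}$ is torsion modulo $I_{\ell-k_0}$. For such $x$, the element $\varepsilon_bx$ is torsion in $V_\ell/I_\ell$. So the image of the torsion of $V_\ell/I_\ell$ in $(\cO/\theta^t)^T$ contains $\bigoplus_b\theta^{\kappa_b}\cO/\theta^t\cO$. Lemma~\ref{lem:size} gives
\begin{equation}\label{eq:kappa}
\sum_{b\in T}(t-\kappa_b)\le50\ell\tau.
\end{equation}

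\smallskip\noindent\textbf{Step 2: an approximate eigenvector.}
Fix an absolute constant $m$ with $\sum_{i=1}^m1/i\ge1000$. Put $d=(m+1)(k_0+1)$ and $d_n=d-n(k_0+1)$. Let $u$ be the generic element of $Z=\ker(V_{k_0+1}\to\cO^T)$. The modules
\[
F_n=u^nV'_{d_n}+I'_d+\theta^tV'_d\qquad(0\le n\le m)
\]
form a decreasing chain in $V_d'$. By Lemma~\ref{lem:size}, $F_0/F_m$ has length at most $50\tau t+50\ell\tau\le100\tau t$. By the choice of $m$, there is $n<m$ with $(n+1)\len(F_n/F_{n+1})\le\tau t/10$.

Let $W=\{w\in V'_{d_n}:u^nw\in F_{n+1}\}$ and $\beta_b=\ord_bW$. Then $V'_{d_n}/W\cong F_n/F_{n+1}$, so \eqref{eq:average} gives
\begin{equation}\label{eq:beta}
\sum_{b\in T}(n+1)\beta_b\le\tau t/10.
\end{equation}
Put $d^*=2md$. We claim that if $\beta_b<t$, there is $e\in V_{d^*}$ with $\ord\pi_b(e)=(n+1)\beta_b$ and the following property: for $k=O(k_0)$ and every $P\in V_k$,
\begin{equation}\label{eq:eigen}
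eP\equiv\pi_b(P)e+\theta^tP^*\quad\text{for some }P^*\in V_{k+d^*}.
\end{equation}

Choose $w\in W$ with $\ord\pi_b(w)=\beta_b$. Subtracting from $w$ an element of $uV'_{d_{n+1}}$ does not change $\pi_b(w)$, so we may assume that $u^nw\in I_d'+\theta^tV_d'$. Since $\beta_b<t$, this forces $n\ge1$. Let $w_0$ be given by Lemma~\ref{lem:generic}, and put $e=w_0^{n+1}\varepsilon_b^n$. Write $E_a=Y_a-y_a(b)$. As $\varepsilon_bE_a\in Z$, we have
\begin{equation}\label{eq:nil}
eE_{a_1}\cdots E_{a_n}\in I_{md}+\theta^tV_{md}\qquad\text{for all }a_1,\dots,a_n\in\cP.
\end{equation}
On the other hand,
\[
Q_a=(1-2y_a(b))E_a-\theta E_{\phi(a)}-E_a^2 .
\]
The linear part of this system is invertible over $\cO$. So each $E_a$ is congruent modulo $I_2$ to an $\cO$-linear combination of the squares $E_{a'}^2$. Applying this $n-1$ times, we find that $E_a$ is congruent to an $\cO$-linear combination of products $E_{a_1}\cdots E_{a_n}$. By \eqref{eq:nil}, $eE_a$ is congruent to an element of $\theta^tV_{md}$. Since $P-\pi_b(P)\in\sum_aE_aV_{k-1}$, the claim follows.

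\smallskip\noindent\textbf{Step 3: lowering the degree.}
Put $\Delta=d^*+2k_0$ and $I=I_{1000\Delta}$. The images of the modules $V_{i\Delta}$ in $V_{1000\Delta}/I$ have nondecreasing ranks, all at most $50\tau$. So for some $0\le i<1000$, the image $C$ of $V_{(i+1)\Delta}$ in $V_{1000\Delta}/(V_{i\Delta}+I)$ has rank at most $\tau/20$. By Lemma~\ref{lem:size}, the torsion of $C$ has length at most $50\ell\tau$.

Fix $k=i\Delta+k_0$, so that $k+d^*+k_0=(i+1)\Delta$. Multiplication by the generic element of $V_{k+d^*}$ defines a map $V'_{k_0}\to C'$. Let $W_1$ be its kernel, and put $\alpha_b=\ord_bW_1$. As $V'_{k_0}/W_1$ embeds in $C'$, \eqref{eq:average} gives
\begin{equation}\label{eq:alpha}
\sum_{b\in T}\alpha_b\le\tau t/20+50\ell\tau.
\end{equation}
If $\alpha_b<t$, apply Lemma~\ref{lem:generic} with exponent $1$ and $X=V_{i\Delta}+I$. We get $g\in V_{k_0}$ with $\ord\pi_b(g)=\alpha_b$ and
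\begin{equation}\label{eq:lower}
g^2V_{k+d^*}\subseteq V_k+I_{1000\Delta+k_0}.
\end{equation}

\smallskip\noindent\textbf{Step 4: an exact eigenvector.}
By \eqref{eq:kappa}, \eqref{eq:beta} and \eqref{eq:alpha}, some $b\in T$ satisfies
\[
2\alpha_b+(n+1)\beta_b+(t-\kappa_b)\le t/5+150\ell<t/2.
\]
Fix this $b$, take $e$ and $g$ as above, and put $f=g^2e$. Then
\[
\nu:=\ord\pi_b(f)<t/2<\kappa_b.
\]
By \eqref{eq:lower} we have $f\equiv x_0$ for some $x_0\in V_k$, and then $\ord\pi_b(x_0)=\nu$. Apply \eqref{eq:eigen} and \eqref{eq:lower} to the monomial basis of $V_k$. This gives an $\cO$-linear map $S:V_k\to V_k$ with
\begin{equation}\label{eq:S}
fP\equiv\pi_b(P)x_0+\theta^tS(P)\qquad(P\in V_k).
\end{equation}

For $\rho$ in the ball $\pi_b(x_0)+\theta^{\nu+1}\cO$, the operator $A_\rho=(1-\theta^t\rho^{-1}S)^{-1}$ is an automorphism of $V_k$. It is the identity modulo $\theta^{t-\nu}$, and $A_\rho-A_{\rho'}$ is divisible by $\theta^{t-2\nu}(\rho-\rho')$. Since $t>2\nu$, the map $\rho\mapsto\pi_b(A_\rho x_0)$ is a contraction of this ball into itself. Let $\rho$ be its fixed point, and put $A=A_\rho$ and $x=Ax_0$. Then $\pi_b(x)=\rho$ has order $\nu<\kappa_b$, so $x$ is not torsion modulo $I_{\ell-k_0}$.

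Applying \eqref{eq:S} to $AP$ gives
\[
(f-\rho)AP\equiv\pi_b(AP)x_0-\rho P\qquad(P\in V_k).
\]
For $P=x_0$ this says that $(f-\rho)x\equiv0$. Multiplying the displayed congruence by $x$, we therefore get
\[
\rho Px\equiv\pi_b(AP)\,x_0x\qquad(P\in V_k).
\]
The element $\pi_b(A1)$ is a unit of $\cO$. Put $z_a=\pi_b(AY_a)/\pi_b(A1)$, so that $z=(z_a)_a$ reduces to $b$ modulo $\theta$. Comparing the cases $P=1$ and $P=Y_a$ gives $\rho(Y_a-z_a)x\equiv0$ for all $a$. Consequently, for $P\in I_3$,
\[
\rho P(z)\,x\equiv\rho Px\equiv0.
\]
Since $x$ is not torsion, $P(z)=0$. Taking $P=Q_a$ and using uniqueness in Hensel's lemma, we see that $z=y(b)$. Thus $\pi_b$ vanishes on $I_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eta=10^{-7}/M$. By \eqref{eq:ben}, it is enough to show that \eqref{eq:assume} is impossible. Assume that it holds, and take $T$, $\tau$, $t$ and $\ell$ as in Proposition~\ref{prop:rank}. By Proposition~\ref{prop:T}, the set $T$ has interpolation in degree $k_0=\lceil40\eta\log_2s\rceil$, and $\ell\ge Mk_0$ for large $s$. Theorem~\ref{thm:zero} therefore gives $b=b_v\in T$ such that $\pi_b$ kills every element of $\cR$ of degree at most $3$ in $Y$. So the products of at most three of the series $y_a(b)$ span a $\QQ$-vector space of dimension at most
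\[
50\ell\tau\ll s\log s.
\]

The series $\theta^{-1}y_a(b)$ form a forward invariant set of preperiodic points of $z(\theta^{-1}-z)$. Each of them determines the itinerary of $a$ at $v$, so they are distinct. By Lemma~\ref{lem:galois}, the same products span a space of dimension $\gg N^{3/2}\ge s^{4/3}$, even over $\CC(\theta)$. For large $s$ this is a contradiction.
\end{proof}

\end{document}
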